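\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}

\title{Emergence of solitary waves from small localized data for gravity water waves in finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A small localized disturbance of a layer of water is expected to disperse at first, and to shed solitary waves much later. We prove this for two dimensional gravity waves over a flat bottom. For any smooth localized data of size $\e$, and up to time $\e^{-3-c}$, the solution is the sum of at most two explicit solitary waves and a remainder which decays at the linear rate. No long wave assumption is made. The main step is to justify, beyond its natural time scale, a KdV approximation whose initial data is a Dirac mass.
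\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the two dimensional gravity water wave equations
\begin{equation}\label{ww}
\eta_t=G(\eta)\psi,\qquad
\psi_t+\eta+\frac12\psi_x^2-\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}=0,\qquad x\in\R .
\end{equation}
They describe an ideal irrotational fluid between a flat bottom at height $-1$ and a free surface at height $\eta(t,x)$, with unit gravity. Here $\psi$ is the trace of the velocity potential on the surface and $G(\eta)$ is the Dirichlet to Neumann operator. Our unknowns are $\eta$ and $v=\psi_x$. Their integrals are conserved, and we set
\[
m_\pm=\frac12\int_\R(\eta_0\pm v_0)\,dx .
\]

The dispersion relation of \eqref{ww} is
\[
\omega(\xi)=\xi\Big(\frac{\tanh\xi}{\xi}\Big)^{\frac12}=\xi-\frac16\xi^3+O(\xi^5).
\]
Localized linear waves therefore decay like $t^{-\frac13}$, with two Airy fronts at $x=\pm t$. Small long waves moving to the right or to the left are modeled by the Korteweg--de Vries (KdV) equations
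\begin{equation}\label{kdv-phys}
\zeta^\pm_t\pm\Big(\zeta^\pm_x+\frac32\zeta^\pm\zeta^\pm_x+\frac16\zeta^\pm_{xxx}\Big)=0 .
\end{equation}
Like KdV, the system \eqref{ww} has arbitrarily small solitary waves \cite{FH}, which are linearly stable \cite{PS}. This sets it apart from the deep water problem, where small localized solutions decay for all time \cite{AD,IP}.

Russell \cite{Ru} produced solitary waves by releasing a heap of water at one end of a tank, and Hammack and Segur \cite{HS} compared such experiments with the inverse scattering theory for KdV. The question we address is whether the full equations \eqref{ww} generate solitary waves from a general small localized disturbance. Two lines of earlier work come close to it.

The first is the justification of \eqref{kdv-phys}, by Craig \cite{Cr} and Schneider--Wayne \cite{SW}, with further developments in \cite{Wr,BCL,AL,Du}. These results hold for times $O(\e^{-3})$, and they concern data $\e^2F(\e x)$ with $F$ smooth. Such data already has the height and the width of a solitary wave.

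The second is the study of data of size $\e$ and unit width. For \eqref{ww}, Harrop-Griffiths, Ifrim and Tataru \cite{HIT} proved existence for times $\e^{-2}$, and pointed to solitary waves as an essential feature of the longer time dynamics. For KdV itself, Ifrim, Koch and Tataru \cite{IKT} distinguish two stages of the evolution. They prove linear decay in the first stage, $t\ll\e^{-3}$. Solitons and dispersive shocks belong to the second.

Our main result describes the full water wave flow well into this second stage. For $m>0$ consider the KdV solitary wave
\[
S_m(t,x)=\frac34m^2\sech^2\Big(\frac{3m}4\Big(x-t-\frac38m^2t\Big)+\frac12\log2\Big).
\]
For $m\le0$ put $S_m=0$, and let $S^\pm(t,x)=S_{m_\pm}(t,\pm x)$.

\begin{theorem}\label{t:main}
There are an integer $s$ and a constant $c>0$ with the following property. If
\begin{equation}\label{data}
\|(\eta_0,v_0)\|_{H^s}+\|x(\eta_0,v_0)\|_{L^2}\le\e\ll1,
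\end{equation}
then the solution to \eqref{ww} exists for $0\le t\le\e^{-3-c}$, and in this range
\begin{equation}\label{main}
\|\eta-S^+-S^-\|_{L^\infty_x}+\|v-S^++S^-\|_{L^\infty_x}\lesssim\e\,t^{-\frac13}.
\end{equation}
\end{theorem}

When $m_\pm\approx\e$ the solitary waves have height $\approx\e^2$. They dominate the error as soon as $t\gg\e^{-3}$, and at the final time they do so by a power of $\e$. For instance, a heap of volume $\mathcal V\approx\e$ released from rest produces exactly two solitary waves, of height $3\mathcal V^2/16$, whatever its shape. A disturbance released from rest with $\mathcal V\le0$ produces none of comparable height. The exponent $c$ is small and we have not tried to optimize it. The global in time behavior is not addressed here.

Theorem~\ref{t:main} is deduced from a universal description of the solution, which also captures the radiation behind the fronts.

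\begin{theorem}\label{t:kdv}
Assume \eqref{data}, and let $\zeta^\pm$ solve \eqref{kdv-phys} with $\zeta^\pm(0)=m_\pm\delta_0$. Then
\[
\|\eta-\zeta^+-\zeta^-\|_{L^\infty_x}+\|v-\zeta^++\zeta^-\|_{L^\infty_x}\lesssim\e^{2+c},\qquad \e^{-3}\le t\le\e^{-3-c}.
\]
\end{theorem}

The energy method behind the long wave results does not apply to this problem. The solitary waves carry only a fraction $O(\e)$ of the energy, and the bulk of it stays at frequencies where KdV is a poor model. In the KdV scaling the data is bounded only in spaces such as $\dot B^{-1/2}_{2,\infty}$. Our proof has three parts.

\begin{description}
\item[(i) Smoothing] The cubic energy estimates of \cite{HIT} reduce \eqref{ww} to a semilinear system. We study it at the level of $\dot B^{-1/2}_{2,\infty}$ in Bourgain's spaces \cite{Bo}, by the argument of Kenig--Ponce--Vega \cite{KPV93}. Such spaces were used for KdV limits of semilinear models in \cite{HKY,HJ}. To reach $L^\infty$ we apply a normal form \cite{Sh} to selected quadratic interactions; see \cite{IT} for a partial normal form combined with Strichartz bounds in the Benjamin--Ono equation.

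\item[(ii) The limiting solution] We need decay on the whole line for KdV with Dirac data, after the soliton is removed. Asymptotics in separate regions are given in \cite{ES,DVZ} for smooth data, and by Liu--Wang \cite{LW} for Dirac data, where a transition region is left out. We obtain a uniform bound by truncating the right and then the left reflection coefficient, and applying a trace formula.

\item[(iii) Polynomial stability] Gronwall's inequality would reach past $\e^{-3}$ by at most a logarithm. To gain a power we prove that the linearized flow around the Dirac solution grows at most polynomially in $\dot B^{-1/2}_{2,\infty}$.
\end{description}

These steps occupy Sections~\ref{s:linear}--\ref{s:bil}, \ref{s:dirac} and \ref{s:lin} respectively. They are combined in Section~\ref{s:boot}.

\section{Notations and function spaces}

\subsubsection*{Parameters:} We first fix a small $\delta>0$, then a large $s$, and then a small $c$. We write $\la N\ra^{a+}$ for $\la N\ra^{a+C\delta}$ with $C$ independent of $\delta$. The KdV variables are
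\[
\tau=\e^3t/6\in[0,T],\qquad y=\e x,
\]
where $T\ge1$. The notation $A\lesssim_TB$ always means a \emph{polynomial} bound $A\le CT^CB$.

\subsubsection*{Frequency decomposition:} Let $\chi$ be an even bump function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We set $P_{\le N}=\chi(D/N)$ and $f_N=P_Nf=(P_{\le N}-P_{\le N/2})f$ for $N\in2^{\mathbb Z}$.

\subsubsection*{Spaces for profiles:} The profile of a wave is its pullback by the linear flow. With $\beta=\frac12-2\delta$, we measure profiles in the restriction spaces
\[
X=H^{\frac12+\delta}([0,T];L^2),\qquad Y=H^{-\beta}([0,T];L^2),
\]
and in their Besov versions
\[
\|f\|_{\cX}=\sup_NN^{-\frac12}\|f_N\|_X,\qquad \|f\|_{\cY}=\sup_NN^{-\frac12}\|f_N\|_Y .
\]
We have $X\subset C([0,T];L^2)$ and $L^{10/9}L^2\subset Y$. The operator $Jf=\int_0^\tau f$ maps $Y$ to $X$ with norm $\lesssim_T1$. On a short interval $I$ its norm is $O(|I|^\delta)$.

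\section{The linear flow}\label{s:linear}

Write $\omega(\xi)=\xi p(\xi)$. For $\xi>0$ the function $\omega$ is the geometric mean of $\xi$ and of the strictly concave function $\tanh\xi$, so $\omega''<0$. Together with the expansions at zero and infinity this gives
\begin{equation}\label{concave}
\omega'>0,\qquad -\omega''\approx-p'\approx\xi\la\xi\ra^{-\frac52},\qquad\xi>0 .
\end{equation}
By van der Corput's lemma,
\begin{equation}\label{vdc}
\|e^{it\omega(D)}P_N\|_{L^1\to L^\infty}\lesssim N\big\la tN^3\la N\ra^{-\frac52}\big\ra^{-\frac12}.
\end{equation}
The inequality $\|f\|_{L^1}^2\lesssim\|f\|_{L^2}\|xf\|_{L^2}$ shows that the dyadic pieces of the data \eqref{data} have $L^1$ norm $O(\e\la N\ra^{-s/2})$. Summing \eqref{vdc}, we see that the linear evolution of this data is $O(\e t^{-\frac13})$.

Next we consider the three wave resonances.

\begin{lemma}\label{l:res}
Let $\Phi=\sum_j\sigma_j\omega(\xi_j)$ on the plane $\xi_1+\xi_2+\xi_3=0$, with $\sigma_j=\pm$. Then $\varrho=\xi_1\xi_2\xi_3/\Phi$ is smooth, and it grows at most polynomially together with its derivatives. If the signs are not all equal and $|\xi_j|\le1$, then $|\Phi|\gtrsim\min_j|\xi_j|$.
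\end{lemma}

\begin{proof}
For equal signs $\Phi$ vanishes on the three lines $\xi_j=0$, so $1/\varrho$ is smooth with bounded derivatives. To bound it from below we may assume that $\xi_1,\xi_2\ge0$. Then by \eqref{concave}
\[
|\Phi|=\xi_1\big(p(\xi_1)-p(\xi_3)\big)+\xi_2\big(p(\xi_2)-p(\xi_3)\big)\gtrsim|\xi_1\xi_2\xi_3|\la\xi_3\ra^{-\frac52}.
\]
Otherwise we may assume that $\Phi=\omega(\xi_1)+\omega(\xi_2)-\omega(\xi_3)$, and we use
\[
-\frac{\Phi}{\xi_3}=p(\xi_3)+\int_0^1\omega'(\xi_2+\theta\xi_3)\,d\theta\ge p(\xi_3).\qedhere
\]
\end{proof}

In the KdV variables the dispersion relation and its cubic approximation are
\[
\Omega(\xi)=6\e^{-3}\omega(\e\xi),\qquad \Omega_0(\xi)=6\e^{-2}\xi-\xi^3,\qquad |\Omega-\Omega_0|\lesssim\e^2|\xi|^5 .
\]
We will use $\Omega$ only at frequencies $N\lesssim M:=\e^{-1-\delta}$. There $\la\e N\ra\lesssim\la N\ra^\delta$, so every fixed power of $\la\e N\ra$ is $\la N\ra^{0+}$. In particular, a smooth symbol of $(\e\xi_1,\e\xi_2)$ with polynomially growing derivatives, localized to $|\xi_j|\lesssim N$, has a kernel of $L^1$ norm $O(\la N\ra^{0+})$.

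If $\ell$ is the evolution under $e^{\pm i\tau\Omega(D)}$ of a measure of total variation $O(1)$, then \eqref{vdc} gives
\begin{equation}\label{disp}
\|\ell_N(\tau)\|_{L^2}\lesssim N^{\frac12},\qquad \|\ell_N(\tau)\|_{L^\infty}\lesssim N\la N^3\tau\ra^{-\frac12}\la N\ra^{0+}.
\end{equation}
We also have the Strichartz bound
\begin{equation}\label{str}
\|e^{\pm i\tau\Omega(D)}f_N(\tau)\|_{L^4L^\infty}\lesssim\la N\ra^{-\frac14+}\|f_N\|_{H^\beta L^2}.
\end{equation}
Indeed, for $N\ge1$ and with $H^{\frac12+\delta}$ on the right this follows from \eqref{disp}, by the $TT^*$ argument and transference. With $H^{\frac14}$ on the right it holds for all $N$ with constant $N^{\frac12}$, by Bernstein's inequality. It remains to interpolate. Both \eqref{disp} and \eqref{str} hold for $\Omega_0$ at all frequencies.

\section{Energy bounds and the rescaled system}

Let $K=p(D)^2=D^{-1}\tanh D$. Our control norm is
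\[
\mathsf a(t)=\|(\eta,v)(t)\|_{W^{4,6}} .
\]

\subsection{The energy bounds}

\begin{proposition}\label{p:energy}
Assume \eqref{data}. The solution exists, and satisfies $\|(\eta,v)(t)\|_{H^{s-2}}\lesssim\e$, for as long as $\int_0^t\mathsf a^2\le1$.
\end{proposition}

\begin{proof}
We translate the results of \cite{HIT} to our variables. There the surface is parametrized conformally by $\alpha+\mathsf W(\alpha)$, the trace of the complex potential is $\mathsf Q$, and $\mathsf R=\mathsf Q_\alpha/(1+\mathsf W_\alpha)$. Put
\[
\mathbf N=\|(\mathsf W_\alpha,\mathsf R)\|_{H^{s-2}\times H^{s-3/2}} .
\]
For $\mathbf N\ll1$ the control norms $\mathsf A,\mathsf B$ of \cite{HIT} are $O(\|(\mathsf W_\alpha,\mathsf R)\|_{C^{3/2}})$. We use the following facts from that paper.
\begin{itemize}
\item The problem is locally well-posed, with persistence of regularity, and solutions continue while $\mathsf A$ and $\int\mathsf B\,dt$ are bounded (Theorem 1).
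\item A surface of size $\e$ in $H^s$ has $\|\mathsf W_\alpha\|_{H^{s-1}}\lesssim\e$ (Theorem 3).
\item For $\mathsf A\ll1$ there is a modified energy whose time derivative is $O(\mathsf A\mathsf B\mathbf N^2)$, and whose sum with the conserved Hamiltonian is comparable to $\mathbf N^2$ (Proposition 8.2).
\end{itemize}
With $\mathsf x=\alpha+\operatorname{Re}\mathsf W$, the two sets of variables are related by
\[
\operatorname{Im}\mathsf W=\eta\circ\mathsf x,\qquad \mathsf W_\alpha=(K^{-1}+i\partial_\alpha)\operatorname{Im}\mathsf W,\qquad \mathsf Q_\alpha=(1+iK\partial_\alpha)(\mathsf x_\alpha\,v\circ\mathsf x).
\]
Thus $\mathbf N(0)\lesssim\e$. While $\mathbf N\ll1$, the chain rule and Mikhlin's theorem give
\[
\|(\eta,v)\|_{H^{s-2}}\lesssim\mathbf N,\qquad \mathsf A+\mathsf B\lesssim\|(\mathsf W_\alpha,\mathsf R)\|_{W^{2,6}}\lesssim\mathsf a .
\]
Gronwall's inequality and a continuity argument finish the proof.
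\end{proof}

\subsection{The quadratic expansion}
We have $G(\eta)\psi=-\theta_x$, where $\theta$ is the surface value of the stream function $\Theta$ which vanishes on the bottom.

\begin{lemma}\label{l:dn}
If $\mathsf a\ll1$, then $\|\theta-Kv-\eta v-K\partial_x(\eta Kv_x)\|_{H^2}\lesssim\mathsf a^3$.
\end{lemma}

\begin{proof}
Write the vertical coordinate as $z+(1+z)\eta$ with $z\in[-1,0]$. For all $\varphi$ vanishing at $z=-1$,
\[
\iint\mathcal G\nabla\Theta\cdot\nabla\varphi=\int v\,\varphi|_{z=0},\qquad
\mathcal G=\begin{pmatrix}1+\eta&-(1+z)\eta_x\\-(1+z)\eta_x&\frac{1+(1+z)^2\eta_x^2}{1+\eta}\end{pmatrix}.
\]
Let $\mathcal G_1$ be the part of $\mathcal G$ which is linear in $\eta$, and $\mathcal P=\frac{\sinh((1+z)D)}{D\cosh D}$. The terms of order zero and one in $\Theta$ are
\[
\Theta_0=\mathcal Pv,\qquad \Theta_1=(1+z)\eta\,\partial_z\Theta_0+\mathcal P\partial_x(\eta Kv_x).
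\]
Their traces are the terms subtracted in the lemma. By Mikhlin's theorem, $\|\partial_x^j\nabla\Theta_0\|_{L^6}\lesssim\mathsf a$ and $\|\partial_x^j\nabla\Theta_1\|_{L^3}\lesssim\mathsf a^2$ for $j\le2$. The remainder $\Theta_2$ solves
\[
\iint\mathcal G\nabla\Theta_2\cdot\nabla\varphi=-\iint\big[(\mathcal G-I-\mathcal G_1)\nabla\Theta_0+(\mathcal G-I)\nabla\Theta_1\big]\cdot\nabla\varphi .
\]
The bracket and its first two $x$ derivatives are $O(\mathsf a^3)$ in $L^2$. Differentiating in $x$ and using coercivity, we get $\|\partial_x^j\nabla\Theta_2\|_{L^2}\lesssim\mathsf a^3$ for $j\le2$. Now integrate in $z$.
\end{proof}

We diagonalize the equations by setting $u^\pm=\frac12(\eta\pm p(D)v)$, so that
\begin{equation}\label{undiag}
\eta=u^++u^-,\qquad v=p(D)^{-1}(u^+-u^-).
\end{equation}
By Lemma~\ref{l:dn}, $\eta_xv-\theta_x+Kv_x$ is $O(\mathsf a^2)$ in $L^3\cap L^6$. Hence \eqref{ww} becomes
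\[
(\partial_t\pm i\omega(D))u^\pm+\partial_xQ^\pm(u,u)=\partial_x\mathcal E^\pm,\qquad \|\mathcal E\|_{L^2}\lesssim\mathsf a^3,
\]
where
\[
Q^\pm=\frac12\big(\eta v+K\partial_x(\eta Kv_x)\big)\pm\frac14p(D)\big(v^2-(Kv_x)^2\big).
\]

\subsection{Truncation and rescaling}
Let $\Pi=\chi(\e^\delta D_x)$. If $s$ is large in terms of $\delta$, the bound in Proposition~\ref{p:energy} gives
\begin{equation}\label{trunc}
\|(1-\Pi)u\|_{H^{10}}+\|\Pi Q(u,u)-Q(\Pi u,\Pi u)\|_{L^2}\lesssim\e^{10}.
\end{equation}
Define $U$ by $\Pi u(t,x)=\frac23\e^2U(\tau,y)$. Then
\begin{equation}\label{U}
(\partial_\tau+i\sigma\Omega(D))U^\sigma+\partial_yB^\sigma(U,U)=\partial_yE^\sigma,\qquad\sigma=\pm .
\end{equation}
Here $U$ and $E$ have frequencies at most $2M$ and $4M$ respectively, and
\begin{equation}\label{E-size}
\|E(\tau)\|_{L^2_y}\lesssim\e^{-\frac72}\big(\mathsf a(t)^3+\e^{10}\big).
\end{equation}
The symmetric form $B^\sigma$ is the rescaling of $4Q^\sigma$. We may take its symbol on $(U^{\sigma_1},U^{\sigma_2})$ to be
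\[
b^\sigma_{\sigma_1\sigma_2}(\e\xi_1,\e\xi_2)\,\chi(\xi_1/2M)\chi(\xi_2/2M),
\]
where $b$ is smooth with polynomially growing derivatives, and $b^\sigma_{\sigma\sigma}(0)=3\sigma$. Since $\widehat{\Pi u}(0)$ is $O(\e)$ in $H^1\subset C^{1/2}$, the data satisfies
\begin{equation}\label{U-data}
\|U(0)\|_{L^1}\lesssim1,\qquad |\widehat U^\sigma(0,\xi)-2\kappa_\sigma|\lesssim|\e\xi|^{\frac12},\qquad \kappa_\sigma:=\frac{3m_\sigma}{4\e}=O(1).
\end{equation}
The profile $f^\sigma=e^{i\sigma\tau\Omega(D)}U^\sigma$ solves an equation of the form
\begin{equation}\label{f}
f=f_0+J\big(\cN(f,f)+F\big),
\end{equation}
where $f_0=U(0)$, the form $\cN$ is symmetric and bilinear, and $F$ is the profile of $\partial_yE$.

We compare this with the decoupled system
\begin{equation}\label{V}
(\partial_\tau+i\sigma\Omega_0(D))V^\sigma+3\sigma\partial_y(V^\sigma)^2=0,\qquad V^\sigma(0)=2\kappa_\sigma\delta_0 ,
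\end{equation}
for which $\zeta^\sigma=\frac23\e^2V^\sigma$. We write the equation for its profile as $g=g_0+J\cN_0(g,g)$.

\section{Bilinear estimates and normal form analysis}\label{s:bil}

\subsection{The bilinear estimates}
In this section $\cM$ is either $\cN$ or $\cN_0$. For inputs at frequencies $N_1,N_2$ and output at frequency $N_3$ we put
\[
N=\max_jN_j,\qquad L=N_1N_2N_3 .
\]
Two of the three frequencies are always comparable to $N$.

\begin{lemma}\label{l:bil}
We have
\begin{equation}\label{bil}
\|P_{N_3}\cM(f_{N_1},h_{N_2})\|_Y\lesssim N_3\la L\ra^{-\frac12}\la N\ra^{-\frac14+}\|f_{N_1}\|_{H^\beta L^2}\|h_{N_2}\|_{H^\beta L^2}.
\end{equation}
If $h$ is a time independent measure of total variation $O(1)$ and $N_1\le N_2$, then
\begin{equation}\label{bil-free}
\|P_{N_3}\cM(f_{N_1},h_{N_2})\|_Y\lesssim_T N_3\la L\ra^{-\frac12}\la N\ra^{-1+}N_2^{\frac12}\|f_{N_1}\|_{H^\beta L^2}.
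\end{equation}
\end{lemma}

\begin{proof}
Extend the profiles to all times and pair the output with a third profile in $H^\beta L^2$. We obtain a trilinear form in three waves, whose kernel has $L^1$ norm $O(N_3\la N\ra^{0+})$. By Lemma~\ref{l:res} the resonance function has size at least $L'$, where $L\lesssim L'\la N\ra^{0+}$.

Split each profile at time frequency $L'/10$. The term with three low time frequencies vanishes. In every other term one wave is bounded in $L^2L^2$ with a gain $\la L'\ra^{-\beta}\lesssim\la L\ra^{-\frac12}\la N\ra^{0+}$. One of the two remaining waves has frequency $\approx N$, and we apply \eqref{str} to it. The last one is placed in $L^4L^2$. This proves \eqref{bil}, and also \eqref{bil-free} for $N\lesssim1$.

For $N\gg1$ in \eqref{bil-free}, the profile $h$ has time frequency zero, so the gain comes from another factor. By \eqref{disp} the free wave has norm $O(N^{-\frac12+})$ in $L^{1/\beta}(\R;L^\infty)$. The last factor is placed in $L^{1/(2\delta)}L^2\supset H^\beta L^2$.
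\end{proof}

\begin{corollary}\label{c:bil}
The form $\cM:\cX\times\cX\to\cY$ is bounded, and the interactions with $N\gtrsim N_0\ge1$ contribute $O(N_0^{-1/5})$ to its norm. Furthermore,
\begin{equation}\label{diff}
\|\cN-\cN_0\|_{\cX\times\cX\to\cY}\lesssim_T\e^{\frac1{50}}.
\end{equation}
\end{corollary}

\begin{proof}
For unit inputs in $\cX$, the right side of \eqref{bil} is at most
\[
N_3^{\frac12}\min(1,L)^{\frac12}\la N\ra^{-\frac14+}.
\]
For fixed $N_3$ and $N$, the sum of $\min(1,L)^{\frac12}$ is $O(\log(2+N))$, and it is $O(N^{\frac32})$ if $N\le1$. The first two claims follow.

For \eqref{diff} we may therefore restrict the inputs to frequencies $\lesssim N_0=\e^{-1/10}$. If the signs $\sigma,\sigma_1,\sigma_2$ are not all equal, Lemma~\ref{l:res} allows us to take $L'\approx(\e N_0)^{-2}L$ in the previous proof. Each dyadic term is then $O(N_3^{\frac12}L^{\frac14}(\e N_0)^{\frac12})$, and the sum is $O(\e^{\frac12}N_0^{\frac54})$ in $\cY$. If the signs are equal, the symbols of $\cN$ and $\cN_0$, oscillatory factors included, differ by
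\[
O\big(|\xi_1+\xi_2|(\e N_0+T\e^2N_0^5)\big).
\]
By the Cauchy--Schwarz inequality this contributes $\lesssim_T\e N_0^3$.
\end{proof}

\subsection{Smoothing and pointwise bounds}
The source term will satisfy
\begin{equation}\label{E}
\|E\|_{L^{10/9}L^2}\le\e^{1.96}.
\end{equation}
Since $E$ has frequency $O(M)$, this implies
\begin{equation}\label{F}
\|F_N\|_Y\lesssim\e^{\frac15}N\la N\ra^{-\frac74}.
\end{equation}

\begin{proposition}\label{p:smooth}
Let $U$ solve \eqref{U} on $[0,T]$, with \eqref{U-data}, \eqref{E} and $\|f\|_\cX\lesssim_T1$. Let $\ell$ be the free wave with the same data, and $W=U-\ell$. Then
\begin{align}
&\|W_N\|_{L^\infty L^2}\lesssim_TN^{\frac12}\la N\ra^{-0.99},\label{smooth}\\
&\sum_N\la N\ra^{\frac1{20}}\|U_N\|_{L^{10/3}L^6}\lesssim_T1,\label{L6}\\
&\|W_N(\tau)\|_{L^\infty}\lesssim_TN^{-\frac16}\tau^{-\frac1{12}},\qquad N\ge1 .\label{point}
\end{align}
The same bounds hold for \eqref{V} if $\|g\|_\cX\lesssim_T1$.
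\end{proposition}

\begin{proof}
Let $w=f-f_0$. Expand $\cM(f,f)$ over $N_1\le N_2$ and split $f_{N_2}=(f_0)_{N_2}+w_{N_2}$. This gives
\[
w=w^{1}+w^{2}+JF .
\]
Summing \eqref{bil-free} as above, we get $\|w^1_N\|_X\lesssim_TN^{\frac12}\la N\ra^{-0.99}$. By \eqref{bil}, a bound $\|w_N\|_X\lesssim_TN^{\frac12}\la N\ra^{-\mu}$ with $\mu\ge0$ implies
\begin{equation}\label{w2}
\|w^2_N\|_X\lesssim_TN^{\frac12}\la N\ra^{-\mu-\frac15}.
\end{equation}
Starting with $\mu=0$ and using \eqref{F}, we reach $\mu=0.99$ in five steps. This proves \eqref{smooth}.

By Bernstein's inequality, $W$ satisfies \eqref{L6}. For the free wave, \eqref{disp} gives
\[
\|\ell_N(\tau)\|_{L^6}\lesssim N^{\frac56}\la N^3\tau\ra^{-\frac13}\la N\ra^{0+}.
\]
The $L^{10/3}$ norm of this is $O(N^{-\frac1{15}+})$ for $N\ge1$, and $\lesssim_TN^{\frac56}$ for $N\le1$. Hence \eqref{L6} holds.

We turn to \eqref{point}, at an output frequency $N_3\ge1$. For $w^2$ and $JF$ it follows from \eqref{w2}, \eqref{F} and Bernstein's inequality. In the same way, by \eqref{bil-free}, the terms in $w^1$ with $N_1\le N^{-3}$ contribute $\lesssim_TN_3^{-\frac12+}$. For each $N\ge N_3$ there remain $O(\log(2N))$ terms of the form
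\[
I=P_{N_3}\int_0^\tau e^{-i\sigma(\tau-\tau')\Omega}\partial_yB(U^{\sigma_1}_{N_1},\ell^{\sigma_2}_{N_2})\,d\tau',\qquad N_2\approx N .
\]
For these we use a normal form. Let $\tilde B$ be obtained from $P_{N_3}\partial_yB$ by dividing the symbol by $i$ times the resonance function. Apart from constants and cutoffs its symbol is $b\varrho/(\xi_1\xi_2)$, so by Lemma~\ref{l:res} its kernel has $L^1$ norm $O(N_1^{-1}N^{-1+})$. Integrating by parts in time and omitting the signs on the inputs,
\begin{align*}
I={}&\tilde B(U_{N_1},\ell_{N_2})(\tau)-e^{-i\sigma\tau\Omega}\tilde B(U_{N_1},\ell_{N_2})(0)\\
&-\int_0^\tau e^{-i\sigma(\tau-\tau')\Omega}\tilde B\big(\partial_yP_{N_1}(E-B(U,U)),\ell_{N_2}\big)\,d\tau' .
\end{align*}
In the first term we use $\|U_{N_1}\|_{L^\infty}\lesssim_TN_1$ and $\|\ell_{N_2}\|_{L^\infty}\lesssim N^{\frac34+}\tau^{-\frac1{12}}$. The second term is a free wave whose data has $L^1$ norm $O(N^{-1+})$, so \eqref{disp} applies to it. Both are $\lesssim_TN^{-\frac14+}\tau^{-\frac1{12}}$ in $L^\infty$.

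By \eqref{L6} and \eqref{E}, the last integrand has $L^1L^2$ norm
\[
\lesssim_TN^{-1+}\big(N\|E\|_{L^1L^2}+\|B(U,U)\|_{L^{5/3}L^3}\|\ell_{N_2}\|_{L^{10/3}L^6}\big)\lesssim_TN^{-1+}.
\]
Its contribution in $L^\infty$ is $\lesssim_TN^{-\frac12+}$. Summing over $N\ge N_3$ gives \eqref{point}. The proof for \eqref{V} is the same, with $E=0$.
\end{proof}

\section{The KdV flow with Dirac data}\label{s:dirac}

The solution to \eqref{V} is $V^\sigma(\tau,y)=q(\tau,\sigma y-6\e^{-2}\tau)$, where $\kappa=\kappa_\sigma$ and
\begin{equation}\label{kdv}
q_\tau+q_{yyy}+6qq_y=0,\qquad q(0)=2\kappa\delta_0 .
\end{equation}
Up to reflection, $g^\sigma$ is the profile of $q$ for the Airy flow.

We solve \eqref{kdv} in $H^{-0.51}$. By \cite{KPV96}, KdV and its linearization are well-posed in this space, on intervals whose length depends only on the norm of the data, with profiles in $H^{\frac12+}_\tau H^{-0.51}$ depending continuously on the data. By \cite{KT,KVZ} the $H^{-0.51}$ norm of the solution is bounded for all time in terms of its initial value.

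Let $\Sigma=2\kappa^2\sech^2(\kappa(y-4\kappa^2\tau)+\frac12\log2)$ for $\kappa>0$, and $\Sigma=0$ otherwise. This is the wave $S_m$ in the KdV variables. The goal of this section is the following result.

\begin{proposition}\label{p:dirac}
Uniformly for $|\kappa|\lesssim1$ and $\tau,\Lambda>0$ we have
\begin{align}
&\|g\|_\cX\lesssim_T1,\label{g}\\
&\|q(\tau)-\Sigma(\tau)\|_{L^\infty}\lesssim|\kappa|\tau^{-\frac13},\label{resolve}\\
&\|q\|_{L^2([0,T];L^\infty(|y|\ge\Lambda))}\lesssim_T\Lambda^{-\frac1{24}}.\label{tail}
\end{align}
The first bound holds for any initial measure of total variation $O(1)$.
\end{proposition}

\begin{proof}[Proof of \eqref{g}]
The results just quoted give $\|g\|_{H^\beta H^{-0.51}}\lesssim_T1$. Consider first outputs $N_3\le1$ in $\cN_0(g,g)$. The inputs of frequency $O(1)$ contribute $\lesssim_TN_3$ in $Y$, by Bernstein's inequality. Those of frequency $N\gg1$ contribute $\lesssim_TN_3^{\frac12}N^{-0.23+}$, by \eqref{bil}. Hence $\|g_N\|_{H^\beta L^2}\lesssim_TN^{\frac12}\la N\ra^{0.01}$ for all $N$. Another application of \eqref{bil} gives $\|\cN_0(g,g)\|_\cY\lesssim_T1$.
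\end{proof}

For the other two bounds we may assume by scaling that $\kappa=\pm1$.

\subsection{Scattering data}
We recall some facts from \cite{DT,Ma,KaT}. Let $q$ be a real Schwartz function. Let $\psi_\pm\sim e^{\pm iky}$ as $y\to\pm\infty$ be the Jost solutions for $-\partial_y^2-q$. The transmission coefficient $\vartheta$ and the reflection coefficient $r$ are defined by $\vartheta\psi_-=\overline{\psi_+}+r\psi_+$. We only meet potentials with at most one eigenvalue $-\kappa^2$. Its norming constant is $\gamma=\|\psi_+(\cdot,i\kappa)\|_{L^2}^{-2}$, and $\gamma=0$ means that there is no eigenvalue.

Let $\bH_y$ be the operator on $L^2(0,\infty)$ with kernel $h(2y+x+x')$, where $h(x)=\frac1{2\pi}\int re^{ikx}dk$. Put
\[
e(x)=e^{-\kappa x},\qquad a=\la(1+\bH_y)^{-1}e,e\ra,\qquad \Gamma=\gamma e^{-2\kappa y}.
\]
The Marchenko equation states that
\begin{equation}\label{glm}
\psi_+=e^{iky}\Big(1+\int_0^\infty\varphi(x)e^{ikx}dx\Big),\qquad (1+\bH_y+\Gamma e\otimes e)\varphi=-h(2y+\cdot)-\Gamma e .
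\end{equation}
Dyson's formula \cite{Dy}, with the rank one term factored out, is
\begin{equation}\label{dyson}
q(y)=\cD(r,\kappa,\gamma)(y):=2\partial_y^2\big[\log\det(1+\bH_y)+\log(1+\Gamma a)\big].
\end{equation}
The KdV flow multiplies $r$ by $e^{8ik^3\tau}$ and $\gamma$ by $e^{8\kappa^3\tau}$. The data depends smoothly on $q$ in the generic case $r(0)=-1$.

Conversely, let $r\in C_0^\infty$, with $r(-k)=\overline{r(k)}$ and $|r|<1$ for $k\ne0$. Suppose that either $|r(0)|<1$, or $r(0)=-1$ and $1-|r|^2\approx k^2$ near zero. Then $(r,\kappa,\gamma)$ is the data of a Schwartz potential. Its coefficient $\vartheta$ is the outer function of modulus $(1-|r|^2)^{\frac12}$, multiplied by $\frac{k+i\kappa}{k-i\kappa}$ if $\gamma>0$. The reflected potential $q(-y)$ has the same spectrum, and its data is
\begin{equation}\label{left}
\tilde r=-\bar r\,\vartheta/\bar\vartheta,\qquad \tilde\gamma=\gamma^{-1}|\operatorname{Res}_{i\kappa}\vartheta|^2\le4\kappa^2\gamma^{-1}\quad(\text{if }\gamma>0).
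\end{equation}

Call $r$ \emph{admissible} if $h$ is real and Schwartz on every right half-line, and $|r|\le1-\frac14k^2\la k\ra^{-2}$. This is a convex class. We set
\[
[r]_y=\sum_{j\le10}\sup_{x\ge0}\la x\ra^{10}|h^{(j)}(2y+x)| .
\]

\begin{lemma}\label{l:hankel}
Let $r$ be admissible, $\frac12\le\kappa\le2$ and $\gamma\ge0$. Then $1+\bH_y$ is invertible, $a\approx1$, and
\begin{equation}\label{inv}
\|\la x\ra^{-1}(1+\bH_y)^{-1}\la x\ra^{-1}\|_{L^2\to L^2}\le36 .
\end{equation}
With $Z=\Gamma a/(1+\Gamma a)$ we have $\gamma\partial_\gamma\cD=2\partial_y^2Z$. Up to a factor $C(1+[r]_y)^C$, the quantities
\[
|\partial_r\cD\cdot\dot r|,\qquad|\partial_\kappa\cD|,\qquad|\gamma\partial_\gamma\cD|
\]
are bounded at $y$ by $[\dot r]_y$, $\la y\ra$ and $\min(1,\Gamma)$ respectively.
\end{lemma}

\begin{proof}
Given a real $u\in L^2(0,\infty)$, solve $u_1'+u_1=u$ with $u_1(0)=0$. By Plancherel's theorem and Hardy's inequality,
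\[
\la(1+\bH_y)u,u\ra\ge\frac1{2\pi}\int(1-|r|)|\hat u|^2dk\ge\frac14\|u_1'\|_{L^2}^2\ge\frac1{36}\|\la x\ra^{-1}u\|_{L^2}^2 .
\]
As $\bH_y$ is compact, invertibility and \eqref{inv} follow. Together with $\|\bH_y\|\le1$ this gives $a\approx1$.

For $j\le2$ the trace norm of $\la x\ra\partial_y^j\bH_y\la x\ra$ is $O([r]_y)$. When \eqref{dyson} is differentiated, each resolvent lies between two such operators or rapidly decaying vectors, so \eqref{inv} applies to it. The bounds are uniform in $\gamma$ because every derivative of $\xi\mapsto\log(1+e^\xi)$ is $O(\min(1,e^\xi))$.
\end{proof}

The next bound comes from the trace formula of Gesztesy--Holden--Simon \cite{GHS}.

\begin{lemma}\label{l:trace}
If $r\in C_0^\infty$ is admissible and $\gamma=0$, then $|\cD|\le\int|k\,r(k)|\,dk$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:hankel} we may multiply $r$ by a constant close to $1$, and so assume that $\sup|r|<1$. Let $q=\cD$. For fixed $y$ the function $\Psi=\vartheta\psi_+\psi_-$ is holomorphic without zeros in the upper half-plane, and $\Psi=1-q/(2k^2)+O(k^{-3})$. Cauchy's formula for $\log\Psi$ gives $q=\frac2\pi\int k\arg\Psi\,dk$. On the real axis $\Psi=|\psi_+|^2(1+r\psi_+/\overline{\psi_+})$, so $|\arg\Psi|\le\frac\pi2|r|$.
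\end{proof}

We now identify the solution to \eqref{kdv}. Let $q^n$ be the KdV solution with data $q^n_0=2\kappa n\rho(ny)$, where $\rho\in C_0^\infty$ is nonnegative and of unit mass. At $\tau=0$,
\[
\vartheta^n=\frac{2ik}{2ik+\int q^n_0e^{iky}\psi_-},\qquad r^n=\frac{-\int q_0^ne^{-iky}\psi_-}{2ik+\int q^n_0e^{iky}\psi_-}.
\]
By the Volterra equation, $e^{iky}\psi_-\to1$ on the support of $q_0^n$, with all $k$ derivatives and uniformly for $\operatorname{Im}k\ge0$. So for large $n$ the coefficient $r^n$ satisfies the size condition for admissibility, has uniformly bounded derivatives, and converges locally. The limits are
\[
r_0=\frac{i\kappa}{k-i\kappa},\qquad \vartheta_0=\frac k{k-i\kappa}.
\]
For $\kappa=-1$ there is no eigenvalue. For $\kappa=1$ there is one, with $\kappa^n\to1$ and $\gamma^n=-i\operatorname{Res}r^n\to1$.

Suppose that an amplitude has bounded derivatives, and multiply it by $e^{8ik^3\tau}$ with $\tau>0$. By nonstationary phase, every Schwartz seminorm of the corresponding function $h(2y+\cdot)$ on $[0,\infty)$ is
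\begin{equation}\label{poly}
O\big((\tau+\tau^{-1}+|y|)^C\big).
\end{equation}
These functions also converge when the amplitudes converge as above. By Lemma~\ref{l:hankel} we can therefore pass to the limit in \eqref{dyson}, and
\[
q(\tau)=\cD(r_\tau,1,\gamma_\tau),\qquad r_\tau=r_0e^{8ik^3\tau},
\]
where $\gamma_\tau=e^{8\tau}$ for $\kappa=1$ and $\gamma_\tau=0$ for $\kappa=-1$.

\subsection{The region $y\ge0$}
Let $\tau\gg1$ and $\mu=(24\tau)^{-\frac13}$. Since $r_0(0)=-1$, we have $h(x)=-\mu A_\mu(\mu x)$, where $A_\mu\to\Ai$ in the Schwartz topology on $[0,\infty)$ as $\mu\to0$. Now
\[
\int_0^\infty x\Ai(x)^2dx=-\frac13\Ai(0)\Ai'(0)<\frac1{25},
\]
so the Hilbert--Schmidt norm of $\bH_y$ is at most $\frac12$ for $y\ge0$. For $j\le2$ we also have
\[
\|\partial_y^j\bH_y\|_{\rm tr}\lesssim\mu^j,\qquad \|\partial_y^j\bH_ye\|_{L^2}\lesssim\mu^{\frac12},\qquad |\la\partial_y^j\bH_ye,e\ra|\lesssim\mu .
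\]
Thus the determinant contributes $O(\mu^2)$ to \eqref{dyson}, while
\[
a=\tfrac12-\la\bH_ye,e\ra+\la(1+\bH_y)^{-1}\bH_ye,\bH_ye\ra=\tfrac12+O(\mu)\quad\text{in }C^2 .
\]
As $\Sigma=2\partial_y^2\log(1+\Gamma/2)$, we conclude that
\begin{equation}\label{right}
|q-\Sigma|\lesssim\tau^{-\frac13},\qquad y\ge0,\quad\tau\gg1 .
\end{equation}

\subsection{The region $y\le0$}
Here the phase $8k^3\tau+2ky$ has stationary points $\pm k_0$, with $k_0=(|y|/12\tau)^{\frac12}$.

\begin{lemma}\label{l:left}
Let $y\le0$ and $\lambda=\tau\max(1,k_0)$. If $\lambda\gg1$ and $\lambda\ge\tau^{-1}$, then $|q(\tau,y)|\lesssim\lambda^{-\frac13}$.
\end{lemma}

\begin{proof}
We have $\lambda\lesssim\tau+|y|$ and $\tau+\tau^{-1}+|y|\lesssim\lambda^3$. Set
\[
k_1=\max(k_0,2\lambda^{-\frac16}),\qquad \varpi=\lambda^{-\frac13}/\min(1,k_1).
\]
Then $\lambda^{-\frac13}\le\varpi\le k_1/4$ and $\tau k_1\varpi=\lambda^{\frac23}$. The cutoffs below are even, take values in $[0,1]$, and are smooth on the scale $\varpi$.

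\emph{The frequencies above $k_1$.} Let $\chi_1=1$ for $|k|\le k_1+\varpi$ and $\chi_1=0$ for $|k|\ge k_1+2\varpi$. The phase in $h(2y+x)$ has derivative $\phi'=24\tau(k^2-k_0^2)+x$. On the support of $1-\chi_1$,
\[
\phi'\gtrsim\lambda^{\frac23}|k|/k_1+x,\qquad |\partial_k^j\phi'|\lesssim\varpi^{-j}\phi' .
\]
Each integration by parts gains $(\phi')^{-\frac12}$, so $[(1-\chi_1)r_\tau]_y=O(\lambda^{-\infty})$. By Lemma~\ref{l:hankel} and \eqref{poly},
\[
q(\tau,y)=q_1(y)+O(\lambda^{-\infty}),
\]
where $q_1$ is the Schwartz potential with data $(\chi_1r_\tau,1,\gamma_\tau)$.

\emph{The eigenvalue.} We now write $q_1(y)=\cD(\tilde r,1,\tilde\gamma)(-y)$, using \eqref{left}. The transmission coefficient of $q_1$ is
\[
\vartheta_0(k)\exp\Big(\frac1{2\pi i}\int\log\frac{1-|\chi_1r_0|^2}{1-|r_0|^2}(k')\,\frac{dk'}{k'-k-i0}\Big).
\]
The logarithm is supported in $|k'|\ge k_1+\varpi$, where it is bounded by $\log(1+k'^{-2})\lesssim\log\lambda$. Its Sobolev norms are bounded by powers of $\lambda$. Since $\vartheta_0/\bar\vartheta_0$ is smooth, it follows that $[\tilde r]_{-y}\lesssim\lambda^C$. Moreover $\tilde\gamma e^{-2|y|}\le4e^{-8\tau-2|y|}$. By Lemma~\ref{l:hankel} we may replace $\tilde\gamma$ by zero, at a cost of $O(\lambda^{-\infty})$.

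\emph{The frequencies below $k_0$.} If $k_1>k_0$, then Lemma~\ref{l:trace} already gives the bound $O(k_1^2)=O(\lambda^{-\frac13})$. Otherwise let $\chi_2=1$ for $|k|\le k_0-2\varpi$ and $\chi_2=0$ for $|k|\ge k_0-\varpi$. The reflection has reversed the phase, and on the support of $\chi_2$ its derivative is
\[
24\tau(k_0^2-k^2)+x\gtrsim\lambda^{\frac23}+x .
\]
On the same set the exponent above is purely imaginary, and its derivatives of order $j\ge1$ are $O(\varpi^{-j}\log\lambda)$. Integrating by parts as before, we get $[\chi_2\tilde r]_{-y}=O(\lambda^{-\infty})$, so this part may also be dropped. What remains is supported in $||k|-k_0|\le2\varpi$, and is bounded by $\la k\ra^{-1}$. Lemma~\ref{l:trace} gives the bound $O(\varpi\min(1,k_0))=O(\lambda^{-\frac13})$.
\end{proof}

\begin{proof}[Proof of \eqref{resolve} and \eqref{tail}]
For $\tau\lesssim1$, \eqref{resolve} follows from the Airy decay, \eqref{g} and Proposition~\ref{p:smooth}. For $\tau\gg1$ it follows from \eqref{right} and Lemma~\ref{l:left}, since $\Sigma\lesssim e^{-8\tau}$ for $y\le0$.

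In view of \eqref{resolve}, it suffices to prove \eqref{tail} for $\Lambda\gg T$, and the times $\tau\le\Lambda^{-\frac14}$ contribute $O(\Lambda^{-\frac1{24}})$. Let $\tau\ge\Lambda^{-\frac14}$. For $y\le-\Lambda$, Lemma~\ref{l:left} applies with $\lambda\gtrsim\Lambda^{\frac38}$. For $y\ge\Lambda$ we have $\Gamma\le e^{-\Lambda}$, and $[r_\tau]_y\lesssim_T\Lambda^{-1}$ by nonstationary phase. Comparing with the zero data by Lemma~\ref{l:hankel}, we get $|q|\lesssim_T\Lambda^{-1}$.
\end{proof}

\section{Polynomial bounds for the linearized flow}\label{s:lin}

In this section waves are identified with their Airy profiles. Then $\cA=2\cN_0(g,\cdot)$ acts on each component, after a reflection if $\sigma=-$, as $z\mapsto-6\partial_y(qz)$. By Corollary~\ref{c:bil} and \eqref{g}, $\|\cA\|_{\cX\to\cY}\lesssim_T1$. Iteration on short intervals shows that $1-J\cA$ is invertible on $\cX$. Let
\[
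\cR=(1-J\cA)^{-1}J
\]
be the solution operator for the inhomogeneous linearized equation with zero data.

\begin{proposition}\label{p:lin}
Uniformly for $|\kappa|\lesssim1$ we have $\|\cR\|_{\cY\to\cX}\lesssim_T1$.
\end{proposition}

We first use inverse scattering to obtain a bound which is local in space and loses derivatives. The compactness of $\cA$ will then remove both defects.

\begin{lemma}\label{l:weak}
Let $\kappa=\pm1$, $\Lambda\gg1$ and $\Lambda^{-1}\le\tau'\le\tau\le\Lambda$. Let $z$ solve
\[
z_\tau+z_{yyy}+6(q^nz)_y=0,\qquad z(\tau')=z_0\in C_0^\infty(-\Lambda,\Lambda).
\]
Then $\|\chi(y/\Lambda)z(\tau)\|_{H^{-1}}\lesssim\Lambda^C\|z_0\|_{L^\infty}$, uniformly for large $n$.
\end{lemma}

\begin{proof}
We may take $z_0$ real with $\|z_0\|_{L^\infty}=1$. For $\tau\le\tau'+1$ the local theory in $H^{-0.51}$ gives
\begin{equation}\label{short}
\|z(\tau)\|_{H^{-1}}\lesssim\Lambda .
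\end{equation}
For later times we view $z$ as the variation of the KdV solution when $q^n(\tau')$ is perturbed in the direction $z_0$, and we differentiate \eqref{dyson}. Dots denote the variations of the scattering data of $q^n$. First order perturbation theory gives
\begin{equation}\label{rdot}
|\dot\kappa|\lesssim1,\qquad \dot r(\tau')=-\frac1{2ik}\int z_0\,\big(\overline{\psi_+}+r(\tau')\psi_+\big)^2dy .
\end{equation}

To bound $\psi_+$ at time $\tau'$ we solve \eqref{glm}. With $h_y=h(2y+\cdot)$,
\[
\varphi=-(1+\bH_y)^{-1}(h_y+\alpha e),\qquad \alpha=\frac{\Gamma}{1+\Gamma a}\big(1-\la(1+\bH_y)^{-1}h_y,e\ra\big).
\]
By \eqref{inv} and \eqref{poly}, $|\alpha|+\|\la x\ra^{-1}\varphi\|_{L^2}\lesssim\Lambda^C$ for $|y|\le\Lambda$. The relation $\varphi=-h_y-\alpha e-\bH_y\varphi$ then bounds all moments of $\varphi$. Hence every $k$ derivative of $\psi_+$ is bounded by a power of $\Lambda$, uniformly in $k\in\R$.

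The integrand in \eqref{rdot} vanishes at $k=0$, so $\dot r$ is smooth there, with polynomial bounds. For $|k|\ge1$, $\dot r(\tau)$ is a sum of three terms with phases $8k^3(\tau+j\tau')$, $j=-1,0,1$, whose amplitudes have derivatives bounded by powers of $\Lambda$. Let $\tau'+1\le\tau\le2\Lambda$ and $|y|\le100\Lambda$. Then $[\dot r(\tau)]_y\lesssim\Lambda^C$ by \eqref{poly}. Also
\[
\dot\gamma(\tau)/\gamma(\tau)=\nu+O(\Lambda),\qquad \nu:=\dot\gamma(\tau')/\gamma(\tau').
\]
Lemma~\ref{l:hankel} now yields
\begin{equation}\label{z-rep}
z(\tau,y)=2\nu\,\partial_y^2Z(\tau,y)+O(\Lambda^C).
\end{equation}
If there is no eigenvalue, the first term is absent and we are done.

Otherwise it remains to bound $\nu$. Define a compactly supported function $\phi$ by
\[
\phi''(y)=\rho(y+20\Lambda)-2\rho(y-20\Lambda)+\rho(y-60\Lambda).
\]
At time $\tau'+1$ the function $Z$ is exponentially close to $1$ on the first bump and to $0$ on the other two. Thus $\int\phi''Z\,dy\ge\frac12$. Pairing \eqref{z-rep} with $\phi$ at this time and using \eqref{short}, we obtain $|\nu|\lesssim\Lambda^C$.
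\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lin}]
Let $\mathsf D=CT^C$ be a bound for $\|J\|$ and $\|\cA\|$. We start from the identity
\[
\cR=J+J\cA J+J\cA\cR\cA J .
\]
It suffices to find $\cA_1$ with
\begin{equation}\label{A1}
\|\cA-\cA_1\|_{\cX\to\cY}\le\tfrac1{10}\mathsf D^{-3},\qquad \|\cA_1\cR\cA_1\|_{\cX\to\cY}\lesssim_T1 .
\end{equation}
Indeed, the identity then gives $\|\cR\|\le CT^C+\frac12\|\cR\|$.

Let $P=P_{\le N_0}$. By Corollary~\ref{c:bil}, we can take $N_0$ to be a power of $\mathsf D$ such that $\|\cA-P\cA P\|\le\frac1{20}\mathsf D^{-3}$. For the remaining estimates we use that $\cX\subset L^\infty H^{-1}$, and that $\partial_y$ maps $L^2H^1$ into $\cY$. By \eqref{resolve}, $\|P\cA P\|\lesssim_TN_0^C|\kappa|$. If $|\kappa|$ is below a suitable negative power of $\mathsf D$, we may therefore take $\cA_1=0$.

Otherwise $|\kappa|^{-1}\lesssim_T1$. We set
\[
\cA_1z=-6\partial_y\big(\chi_\Lambda P(q\,P(\chi_\Lambda z))\big),\qquad \chi_\Lambda=1_{\tau\ge1/\Lambda}\,\chi(y/\Lambda).
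\]
Split $q$ at $|y|=\Lambda/2$. We use \eqref{tail} for the outer part, the decay of the kernel of $P$ for the inner part, and \eqref{resolve} for $\tau\le1/\Lambda$. This gives
\[
\|P\cA P-\cA_1\|\lesssim_TN_0^C\Lambda^{-\frac1{24}} .
\]
The first bound in \eqref{A1} follows if $\Lambda$ is a large power of $\mathsf D$.

Let $\cA^n,\cR^n$ be the operators associated to $q^n$. The function $\cA_1z$ is smooth in $y$, is supported in $\{\tau\ge\Lambda^{-1},\ |y|\le2\Lambda\}$, and has size $\lesssim_T\|z\|_\cX$. Also $\|\cA_1z\|_\cY\lesssim_T\|\chi_\Lambda z\|_{L^\infty H^{-1}}$. Duhamel's formula and Lemma~\ref{l:weak}, rescaled by $|\kappa|$, give
\[
\|\cA_1\cR^n\cA_1\|\lesssim_T1 .
\]
Finally, the profiles of $q^n-q$ are bounded in $\cX$, and each of their dyadic pieces tends to zero in $H^\beta L^2$. The dyadic sums in Corollary~\ref{c:bil} converge uniformly, so $\cA^n\to\cA$ in norm. Hence $\cR^n\to\cR$, and the second bound in \eqref{A1} follows.
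\end{proof}

\section{The bootstrap argument}\label{s:boot}

\subsection{Existence of the solution}
Let $1\le T\le\e^{-c}$ and $t_0\le6T\e^{-3}$. We make the bootstrap assumption that the solution exists on $[0,t_0]$, with
\begin{equation}\label{boot}
\|\mathsf a\|_{L^{10/3}(0,t_0)}\le\e^{\frac{14}{15}-\frac1{100}}.
\end{equation}
By H\"older's inequality $\int_0^{t_0}\mathsf a^2\le\e^{\frac12}$, so Proposition~\ref{p:energy} applies. Thus \eqref{U} holds up to the corresponding time $\tau_0$. We extend $E$ by zero to $[0,T]$. By \eqref{E-size},
\[
\|E\|_{L^{10/9}_\tau L^2_y}\lesssim\e^{-\frac72+\frac{27}{10}}\|\mathsf a\|_{L^{10/3}_t}^3+\e^6\lesssim\e^{1.97},
\]
which gives \eqref{E} and \eqref{F}.

We solve \eqref{f} on all of $[0,T]$ in the form $f=g+d+z$, where $d=f_0-g_0$. The equation for $z$ is
\[
z=\cR\big[\cN_0(z,z)+\cN_0(d,2g+2z+d)+(\cN-\cN_0)(f,f)+F\big].
\]
By \eqref{U-data}, $\|d\|_\cX\lesssim_T1$ and $\|P_{\le N}d\|_\cX\lesssim_T(\e N)^{\frac12}$. Splitting $d$ at frequency $\e^{-1/10}$ and using Corollary~\ref{c:bil}, we get $\|\cN_0(d,\cdot)\|_{\cX\to\cY}\lesssim_T\e^{\frac1{50}}$. We combine this with \eqref{diff}, \eqref{F}, \eqref{g} and Proposition~\ref{p:lin}. For small $c$, the contraction principle gives a solution with
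\begin{equation}\label{z}
\|z\|_\cX\lesssim_T\e^{\frac1{50}}.
\end{equation}
Because of the frequency cutoffs, \eqref{f} is an ordinary differential equation in $L^2$. By uniqueness, $f$ is the profile of $U$ on $[0,\tau_0]$.

Since $\|f\|_\cX\lesssim_T1$, Proposition~\ref{p:smooth} applies. Undoing the scaling in \eqref{L6}, and using \eqref{undiag} and \eqref{trunc}, we obtain
\[
\|\mathsf a\|_{L^{10/3}(0,t_0)}\lesssim_T\e^{\frac{14}{15}-5\delta}.
\]
This improves \eqref{boot} if $\delta$ and $c$ are small. By continuity and Proposition~\ref{p:energy}, the solution exists and all of the above bounds hold up to $t_0=6T\e^{-3}$.

\subsection{Proof of Theorem~\ref{t:kdv}}
Take $T=\e^{-c}$ and $\tau\ge\frac16$. In view of \eqref{undiag} we must compare $\mathfrak mU$ with $V$, where $\mathfrak m$ is either $1$ or $p(\e D)^{-1}$. We have
\[
\mathfrak mU^\sigma-V^\sigma=\mathfrak me^{-i\sigma\tau\Omega}(d+z)^\sigma+\big(\mathfrak me^{-i\sigma\tau\Omega}-e^{-i\sigma\tau\Omega_0}\big)g^\sigma .
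\]
Let $N_*\approx\e^{-\frac1{100}}$ be dyadic. By \eqref{z} and Bernstein's inequality,
\[
\|P_{\le N_*}(\mathfrak mU-V)\|_{L^\infty}\lesssim_TN_*\big(\e^{\frac1{50}}+(\e N_*)^{\frac12}+\e^2N_*^5\big)\lesssim\e^{\frac1{100}}.
\]
For $N>N_*$ we estimate the two solutions separately. By \eqref{disp} and \eqref{point},
\[
\|\mathfrak mU_N(\tau)\|_{L^\infty}+\|V_N(\tau)\|_{L^\infty}\lesssim_TN^{-\frac17}.
\]
Altogether $\|\mathfrak mU-V\|_{L^\infty}\lesssim_T\e^{\frac1{700}}$, which is $O(\e^c)$ for small $c$. Scaling back and using \eqref{trunc}, we obtain the theorem. \qed

\subsection{Proof of Theorem~\ref{t:main}}
In the original variables, \eqref{resolve} reads
\[
\|\zeta^\pm-S^\pm\|_{L^\infty}\lesssim|m_\pm|\,t^{-\frac13}.
\]
For $\e^{-3}\le t\le\e^{-3-c}$ we have $\e^{2+c}\le\e t^{-\frac13}$, so \eqref{main} follows from Theorem~\ref{t:kdv}.

For $t\le\e^{-3}$ we take $T=1$. Then \eqref{smooth} and \eqref{point} give $\|\mathfrak mW\|_{L^\infty}\lesssim\tau^{-\frac1{12}}\le\tau^{-\frac13}$, so $W$ contributes $O(\e t^{-\frac13})$ to $(\eta,v)$. The free wave obeys the same bound by Section~\ref{s:linear}, and so do the waves $S^\pm=O(\e^2)$. \qed

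\end{document}
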